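\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\xist}{\xi_{\mathrm{st}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

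\title[Stable homology of spaces of contact structures]{Stable homology
of spaces of contact structures on lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute the stable mod~$2$ homology of the space of contact structures
on the $3$-sphere and on every lens space. Stabilisation means
connected sum with a certain loop of overtwisted structures.
The contact structures equipped with a homotopy to a given plane field
have the stable homology of a single sphere, whose dimension is determined
by the $d_3$-invariant and the Ozsv\'ath--Szab\'o correction term.
On these manifolds, the stable defect of Eliashberg's
$h$-principle is therefore Heegaard Floer homology.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the space of all contact structures on a lens
space, and the question how far it is from the space of tangent
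$2$-plane fields.

This question arises in the study of Legendrian rational unknots. Those with
tight complement were classified by Geiges and Onaran~\cite{GO}
for $L(p,1)$ and $L(5,2)$, and by Chatterjee, Etnyre, Min and
Mukherjee~\cite{CEMM} in general, in both cases up to contactomorphism.
As noted in~\cite{GO}, a finer classification has to contend with
contactomorphisms that are smoothly but not contact isotopic to the
identity, that is, with loops of contact structures.

Eliashberg's $h$-principle~\cite{El89} describes all families of contact
structures with a common overtwisted disc. Chekanov and
Vogel~\cite{Vo} discovered that without a common disc it fails for loops
on~$S^3$, in the homotopy class with $d_3=1/2$.
Fern\'andez~\cite{Fe} has singled out a class of overtwisted structures
for which it does not fail. For families of tight structures
see~\cite{EM21,FMP}. Mu\~noz-Ech\'aniz~\cite{ME} has constructed a
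homomorphism from the homology of the space of contact structures to monopole
Floer homology. This suggests that Floer theory accounts for a part of the
failure of the $h$-principle. We show that on lens spaces, in the
stable limit, it accounts for all of it.

For a plane field $\eta$ on a closed $3$-manifold~$Y$, let $\Fib(Y,\eta)$ be
the space of contact structures equipped with a homotopy to~$\eta$.
The $h$-principle would say that this space is contractible. Write $\eta+k$
for the plane field obtained by raising $d_3$ by $k$ inside a ball.
The two overtwisted discs in a bypass triangle define a loop $x$
of contact structures on the ball, and connected sum with this loop gives a map
$\wt{H}_j(\Fib(Y,\eta))\rightarrow\wt{H}_{j+1}(\Fib(Y,\eta+1))$.
Our main result, Theorem~\ref{thm:lens}, says that if $Y$ is $S^3$ or a
lens space, then
\[ \varinjlim_k\wt{H}_{j+k}\bigl(\Fib(Y,\eta+k);\Z_2\bigr)=
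\begin{cases}
\Z_2 & \text{for $j=d_3(\eta)+\frac12-d(Y,\fs_\eta)$,}\\
0    & \text{otherwise.}
\end{cases} \]
Here $d(Y,\fs_\eta)$ is the correction term~\cite{OS03} of the
spin$^c$ structure of~$\eta$. So the right-hand side is
$\widehat{HF}(-Y,\fs_\eta)$ in degree $j-d_3(\eta)-1/2$.
As a consequence we obtain the stable homology of the space of contact
structures itself (Corollary~\ref{cor:cont}). For the ball it
is that of $\Omega^3_0S^2$, shifted by the Hopf invariant, in analogy with
the theorem of Atiyah and Jones~\cite{AJ} on instantons.

The proof does not analyse bifurcations of characteristic foliations.
Instead, we compute the space of contact structures on $S^3$ in
terms of itself. We remove a highly stabilised Legendrian unknot
and cut the complement along meridional discs. This expresses the
homology of the space as the Hochschild homology of a category
of contact structures on $D^2\times I$, whose morphism spaces are again
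spaces of contact structures on the ball. The resulting
identity forces the category to be rigid: an $A_\infty$-functor
out of it is determined by its values on tight structures. That allows us
to compare it with the algebraic model of Honda and Tian~\cite{HT}.
Legendrian rational unknots then carry the result
from $S^3$ to all lens spaces.

Several ideas are borrowed. The contact category is due to Honda and to
Walker, see~\cite{HT}, and Cooper~\cite{Co} studied what happens when
bypass triangles are formally made exact. A parametric Fuchs--Tabachnikov
theorem was proved by Casals and del Pino~\cite{CdP}. Limits over
stabilisations of a Legendrian knot were used in sutured Floer
homology in~\cite{EVZ}. Resolving a space by finite sets of cuts is
familiar from cobordism categories~\cite{GMTW}, and localising a directed
category from~\cite{GPS}.

We work mod~$2$ throughout, and we do not obtain a range in which the direct
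limit is attained. We expect the comparison with $\widehat{HF}$ to hold for
every rational homology sphere, but we do not prove this.

The paper is arranged as follows. Section~\ref{section:spaces} defines
the stable homology and shows that bypass triangles are exact in it.
In Sections \ref{section:knots} and~\ref{section:discs} we remove
a Legendrian knot and cut along discs, respectively.
Section~\ref{section:unknot} applies both operations to the unknot, and
Section~\ref{section:obstruction} recalls some obstruction theory.
Sections \ref{section:sphere} and~\ref{section:lens} contain
the computation for $S^3$ and for lens spaces.

\section{Spaces of contact structures}
\label{section:spaces}
Plane fields are cooriented and contact structures are positive. Chains and
homology have coefficients in $\F=\Z_2$, and $\wt{C}_*$ denotes the kernel of
the augmentation. We use convex surface theory as in~\cite{Gi,Ho}.

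\subsection{The homotopy fibre}
Let $M$ be a compact, connected, oriented $3$-manifold, and $\eta$ a plane field
that is contact near $\partial M$. The boundary is taken to be convex,
possibly with Legendrian edges. Let $\Dist(M,\eta)$ be the space of
plane fields that equal $\eta$ near $\partial M$ and are homotopic to $\eta$
relative to the boundary. Let $\Cont(M,\eta)$ be the subspace of contact
structures. The homotopy fibre of the inclusion is
\[ \Fib(M,\eta)=\{\text{paths $(\xi_s)_{s\in[0,1]}$ in $\Dist(M,\eta)$
with $\xi_0$ contact and $\xi_1=\eta$}\}. \]
All spaces are regarded as simplicial sets of smooth families, and
`near' refers to a neighbourhood that is uniform on each simplex.
We call a path tight or overtwisted if $\xi_0$ is.

More generally, one may prescribe along $\partial M$ the germ of a path from
a contact structure to~$\eta$. Up to homotopy equivalence this only amounts to
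a change of~$\eta$. Eliashberg's theorem~\cite{El89} takes the following form.
\begin{itemize}
\item[(E)] The space of paths with a prescribed germ along an overtwisted
disc of $\xi_0$ is contractible. So is $\Fib(M,\eta)$ if every collar of
$\partial M$ is overtwisted.
\end{itemize}

If $b\subset M$ is a Darboux ball for $\eta$, then
$\Fib(M\setminus b,\eta)\rightarrow\Fib(M,\eta)$ is a weak equivalence.
Indeed, $\Cont$ and $\Dist$ both fibre over the $2$-sphere of planes at
the centre of~$b$. By the Darboux theorem with parameters, the fibres are
equivalent to the corresponding spaces for $M\setminus b$.

We shall often deform a family $\xi_{u,s}$ of paths as follows. Let $g_{u,s}$
be diffeomorphisms supported in the interior of $M$, with $g_{u,1}=\mathrm{id}$.
Then $g_{u,1-r(1-s)}^*\xi_{u,s}$, $r\in[0,1]$, is a homotopy in $\Fib(M,\eta)$
from $\xi_{u,s}$ to $g_{u,s}^*\xi_{u,s}$. We refer to this as
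\emph{pulling back}.

\subsection{Balls}
Let $(B,\xist)$ be the standard ball. The plane fields on $B$ that are
standard near $\partial B$ form a space equivalent to $\Omega^3S^2$.
Its components are represented by $\eta_k=\xist+k$, $k\in\Z$, and
each has fundamental group $\pi_4(S^2)=\Z_2$. The generator $\tau$ of this group
acts on $\Fib_k:=\Fib(B,\eta_k)$. Set
\[ A_{k,d}=\wt{H}_d(\Fib_k). \]
Placing two balls side by side defines a product
$A_{k,d}\otimes A_{l,d'}\rightarrow A_{k+l,d+d'}$, which is
well defined, associative and commutative up to the action of~$\tau$.

By~\cite{El89}, the overtwisted structures in $\Cont(B,\eta_k)$ form a connected
space whose fundamental group surjects onto that of $\Dist(B,\eta_k)$.
So the overtwisted part of $\Fib_k$ is connected. By~\cite{El92}, the tight
part is empty for $k\neq0$, and for $k=0$ its components are permuted
transitively by~$\tau$. Hence
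\begin{equation}
\label{eqn:A0}
A_{k,0}=0\quad\text{for $k\neq0$},\qquad A_{0,0}/(1+\tau)=\F.
\end{equation}

\begin{lem}
\label{lem:ball}
Let $C$ be a ball with prescribed boundary data, and $\Gamma$ the dividing
set on its rounded boundary.

{\rm (a)} If $\Gamma$ is disconnected, then $\Fib(C)$ is contractible.
If $\Gamma$ is connected, there is a unique integer $w$, the \emph{weight}
of~$C$, such that inserting a ball into the tight structure on $C$ defines
an equivalence $\Fib_w\rightarrow\Fib(C)$. This map is well defined up to
homotopy and~$\tau$.

{\rm (b)} Let $C$ be glued from two balls $C',C''$ with connected dividing
sets. If their tight structures glue to a tight structure, then the weights add,
and $\Fib(C')\times\Fib(C'')\rightarrow\Fib(C)$ induces the product
on~$A$, up to~$\tau$. Otherwise this map is nullhomotopic. Gluing with a
fixed overtwisted path is always nullhomotopic.

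{\rm (c)} Let $C$ be contained in a larger ball or in~$S^3$. Extension by a
fixed path on the complement is an equivalence, provided it extends the tight
structure on $C$ to a tight structure.
\end{lem}

\begin{proof}
The first statement follows from Giroux's criterion and~(E). If $\Gamma$ is
connected, the tight structure on $C$ is unique~\cite{El92}, and it is obtained
from any Darboux ball $b\subset C$ by attaching an invariant collar.
A compact family is standard on a thin collar, which a contact isotopy
enlarges to $C\setminus b$. So extension by the tight structure identifies,
up to homotopy, the contact structures and the plane fields on $b$ with those
on~$C$. There is exactly one $w$ for which the extension of $\eta_w$
is homotopic to the reference plane field. There are two classes of
such homotopies, which differ by~$\tau$. All other choices range
over connected spaces.

Parts (b) and (c) follow by inserting Darboux balls into $C',C''$ or $C$.
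If the glued structure is overtwisted, there is a fixed overtwisted disc
outside these Darboux balls, and by (E) the gluing map factors through a
contractible space.
\end{proof}

\subsection{The stable homology}
Start from a disc with three parallel dividing arcs, and attach the bypasses of
a bypass triangle in cyclic order, see~\cite[Section~2]{HT}.
This gives a contact structure $\beta$ on $D^2\times[0,\infty)$ with one bypass
in each layer $D^2\times[i-1,i]$. Set $E_{ij}=\Fib(D^2\times[i,j],\beta)$.
A single layer has weight~$0$. Two consecutive layers form a ball with
disconnected dividing set, so $E_{i,i+2}$ is contractible. Three layers
have weight~$1$, because a bypass triangle lowers the Hopf invariant
by~$1$~\cite{Hu}, that is, it raises $d_3$ by~$1$.

Let $b_i\in\wt{C}_0(E_{i-1,i})$ be the difference between the constant path
and an overtwisted path. We write stacking as juxtaposition, and choose
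$1$-chains $h_i$ with $\partial h_i=b_ib_{i+1}$. The Massey product
\begin{equation}
\label{eqn:x}
x=[\,b_ih_{i+1}+h_ib_{i+2}\,]\in\wt{H}_1(E_{i-1,i+2})=A_{1,1}
\end{equation}
has no indeterminacy. By the rotational symmetry of the triangle it is
independent of~$i$, up to~$\tau$.

Homotope $\eta$ such that it has a Darboux ball $b\subset M$.
The gluing map $\Fib(M\setminus b,\eta)\times\Fib_1\rightarrow\Fib(M,\eta+1)$
and the class $x$ define a homomorphism
$\wt{H}_j(\Fib(M,\eta))\rightarrow\wt{H}_{j+1}(\Fib(M,\eta+1))$.
Iterating with smaller and smaller balls inside~$b$, we define the
\emph{stable homology}
\[ \HH_j(M,\eta)=\varinjlim_k\wt{H}_{j+k}\bigl(\Fib(M,\eta+k)\bigr). \]
Inserting $x$ into another ball $b'$ commutes with inserting it into~$b$.
The two operations differ by an isomorphism, induced by a homotopy of
plane fields that moves $b'$ to~$b$. Hence insertion into any ball gives an
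isomorphism $\HH_j(M,\eta)\cong\HH_{j+1}(M,\eta+1)$. Up to isomorphism,
$\HH_*(M,\eta)$ depends only on the dividing set and the homotopy class of~$\eta$.

\begin{prop}
\label{prop:triangle}
Let $M_0\subset M_1\subset M_2\subset\ldots$ be obtained by attaching
the bypasses of a bypass triangle to $\partial M_0$ in cyclic order,
with $\eta$ extended by their contact structures. Then the sequence
$\HH_j(M_0)\rightarrow\HH_j(M_1)\rightarrow\HH_j(M_2)\rightarrow\cdots$
is exact.
\end{prop}

\begin{proof}
There are associative gluing maps $\Fib(M_i)\times E_{ij}\rightarrow\Fib(M_j)$.
They commute with insertions into a ball far from the boundary, so the
chains $b_i,h_i$ act on the direct limits of the reduced chain complexes.
The $b_i$ induce the maps in the statement, and the $h_i$ are nullhomotopies of
their compositions. The operator $b_ih_{i+1}+h_ib_{i+2}$ inserts $x$ near the
boundary, so it is a quasi-isomorphism. These are the hypotheses of the
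triangle detection lemma~\cite[Lemma~4.2]{OS05}. It says that the cone of each
map is quasi-isomorphic to the next complex.
\end{proof}

\section{Legendrian knots in families}
\label{section:knots}
We need a version of the parametric Fuchs--Tabachnikov
theorem~\cite[Theorem~7]{CdP} in which the contact structure varies.
We derive it from the classical theorem~\cite{FT}, \cite[Theorem~1]{DG}:
smoothly isotopic Legendrian knots in any contact $3$-manifold have
Legendrian isotopic stabilisations.

Let $W=\R/\Z\times\R^2$, with coordinates $(\varphi,y,z)$ and contact form
$\alpha=\cos y\,dz-\sin y\,d\varphi$. The circle $L_0=\{y=z=0\}$ is Legendrian.

\begin{lem}
\label{lem:pattern}
Let $\vartheta_p\colon\R/\Z\rightarrow\R$ be a compact smooth family of
functions, and $\varepsilon>0$. There is a smooth family of Legendrian
embeddings $\Lambda_p$ of the circle into
\[ \{|y-\vartheta_p(\varphi)|<\varepsilon,\ |z|<\varepsilon\}\subset W \]
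such that $\Lambda_p$ is one fixed stabilisation $\Lambda_*$ of $L_0$ whenever
$\vartheta_p=0$.
\end{lem}

\begin{proof}
Suppose $|\vartheta_p|\leq\Theta$. We first construct a path of Legendrian knots
$\gamma_c\subset\{|y-c|<\varepsilon/2\}$, $c\in[-\Theta,\Theta]$, with $\gamma_0$ a
stabilisation of~$L_0$. For $c_j=j\varepsilon/8$, choose a Legendrian
approximation $K_j$ of the circle $\{y=c_j,\,z=0\}$, with $K_0=L_0$.
By the classical theorem, $K_j$ and $K_{j+1}$ have stabilisations that are
Legendrian isotopic inside $\{c_{j-1}<y<c_{j+2}\}$. A Legendrian isotopy
can be stabilised as a whole, so after further stabilisations these finitely many
isotopies can be concatenated.

Lift to curves $\gamma_c\colon\R\rightarrow\R^3$ with
$\gamma_c(t+1)=\gamma_c(t)+(1,0,0)$. For a large integer $n$, consider the closed
curve
\[ t\longmapsto\gamma_{\vartheta_p(t/n)}(t),\quad t\in\R/n\Z, \]
in $\R/n\Z\times\R^2$. Its first coordinate differs from $t$ by a bounded amount.
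On intervals of bounded length it is $O(1/n)$-close, in every $C^r$-norm,
to one of the~$\gamma_c$. So it is embedded, with a tubular neighbourhood of
uniform size, and the value $e(t)$ of $\alpha$ on its tangent vector is $O(1/n)$.

Extend $e(t)\,dt$ to this neighbourhood, cut it off, and subtract it from~$\alpha$.
The curve is Legendrian for the new form. Gray's theorem, applied to the linear
interpolation, moves it by $O(1/n)$ to a curve that is Legendrian
for~$\alpha$. This correction is smooth in~$p$, and trivial if $\vartheta_p=0$.
Finally, apply the contactomorphism $(\varphi,y,z)\mapsto(\varphi/n,y,z/n)$.
For large $n$ the result $\Lambda_p$ lies in the required region. The knot
$\Lambda_*$ is a rescaled $n$-fold cover of~$\gamma_0$, and hence a
stabilisation of $L_0$ inside $\{|y|,|z|<\varepsilon\}$.
\end{proof}

\begin{prop}
\label{prop:FT}
Let $N_1\subset M$ be a standard neighbourhood of a Legendrian knot, in a region
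where $\eta$ is contact. Let $N_1\supset N_2\supset\ldots$ be standard
neighbourhoods of successive stabilisations, with both signs occurring
infinitely often. Then the inclusion
$\bigcup_n\Fib(M\setminus N_n,\eta)\subset\Fib(M,\eta)$
is a weak equivalence.
\end{prop}

\begin{proof}
Let $\xi_{u,s}$ be a family of paths parametrised by a disc~$Z$. After
renumbering, we may assume that it equals $\eta$ near $N_1$ for $u\in\partial Z$.
We deform it relative to $\partial Z$ until it equals $\eta$ near some $N_n$.
Write $p=(u,s)$, and let $Z_0\subset Z\times[0,1]$ be the set where $s=1$ or
$u\in\partial Z$. This is a deformation retract. Identify a thin
neighbourhood $U$ of the core of $N_1$ with a neighbourhood of $L_0$ in~$W$.

\emph{Step 1.} Choose nowhere vanishing sections $X_p$ of $\xi_p|_U$ that equal
$\partial_y$ for $p\in Z_0$. The complement of a line in $\R^3$ is connected
and has full convex hull. So embeddings of a circle transverse to $X_p$
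satisfy the parametric and relative $h$-principle, by Gromov's theorem on
directed embeddings \cite[2.4.5]{Gr}, \cite[Section~19.4]{EM02}.
A formal solution exists because $Z_0$ is a deformation retract.
We obtain a family of knots in~$U$, transverse to $X_p$ and equal to $L_0$ for
$p\in Z_0$. Thicken them to ribbons transverse to~$X_p$, and flow along~$X_p$.
This gives embeddings of a thin tube about $L_0$ that send $\partial_y$ to~$X_p$
and are the inclusion for $p\in Z_0$. We extend them to diffeomorphisms and
pull back. Near $L_0$ we now have
\[ \xi_p=\ker(\cos\theta_p\,dz-\sin\theta_p\,d\varphi), \]
with real-valued functions $\theta_p$ that equal $y$ for $p\in Z_0$.
The contact condition for $s=0$ reads $\partial_y\theta_{u,0}>0$.

\emph{Step 2.} By a linear homotopy, cut off near~$L_0$, we replace
$\theta_{u,s}$ by $(1-s)\theta_{u,0}+sy$. This changes nothing for
$s\in\{0,1\}$ or $u\in\partial Z$. On a thin tube $U'$, the map
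$T_p(\varphi,y,z)=(\varphi,\theta_p,z)$ is now a contact embedding
$(U',\xi_p)\rightarrow W$ for every~$p$. Its image contains
the region of Lemma~\ref{lem:pattern} for
$\vartheta_p(\varphi)=\theta_p(\varphi,0,0)$ and some uniform~$\varepsilon$.

Extend the Legendrian isotopies $s\mapsto\Lambda_{u,s}$ to contactomorphisms
$g_p$ of $W$, with $g_p(\Lambda_*)=\Lambda_p$ and $g_p=\mathrm{id}$ for
$p\in Z_0$. On a thin neighbourhood $N'$ of $\Lambda_*$, the maps
$T_p^{-1}g_p$ are contact embeddings $(N',\eta)\rightarrow(U',\xi_p)$, and
they are the inclusion for $p\in Z_0$. After pulling back by an extension of
them, $\xi_p=\eta$ on $N'$ for all~$p$.

\emph{Step 3.} For large $n$, the core of $N_n$ is Legendrian isotopic
in $N_1$ to a stabilisation of~$\Lambda_*$. So there is a contact isotopy
of~$\eta$, supported in~$N_1$, that moves $N_n$ into the interior of~$N'$.
Applying it to the whole family completes the deformation.
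\end{proof}

\section{Cutting along discs}
\label{section:discs}
Let $V$ be a solid torus whose convex boundary is in standard form and ruled
by meridians. Let $D\times[0,1]\subset V$ be a slab of meridional discs
$D\times\{t\}$ bounded by ruling curves, on which $\eta$ is $t$-invariant.

A \emph{cut} $P$ consists of a level $t_P\in(0,1)$ and the germ along
$D\times\{t_P\}$ of a path of plane fields~$P_s$. We require that
$P_1=\eta$, and that $P_s=\eta$ near $\partial D$. Moreover, $P_0$ must be a contact
structure with a contact vector field that is transverse to the disc and equals
$\partial_t$ near~$\partial D$. Write $\Gamma_P$ for the dividing set, and $P<Q$ if
$t_P<t_Q$. The notation $P\leq Q$ means $P<Q$ or $P=Q$.

Let $\Fib_P\subset\Fib(V,\eta)$ be the subspace of paths with germ~$P$.
Two cuts $P<Q$ divide $V$ into two balls. Let $\In(P,Q)$ be the
space $\Fib$ of the ball $D\times[t_P,t_Q]$, and $\Out(P,Q)$ that of the other ball,
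with the germs $P$ and $Q$ as boundary data. Put $\Out(P,P)=\Fib_P$.
Gluing and the shuffle product make
\[ \cK(P,Q)=C_*(\In(P,Q)),\quad P<Q, \]
into a directed dg category, to which we adjoin units formally.

The complexes $\cM(P,Q)=\wt{C}_*(\Out(P,Q))$, $P\leq Q$, form an
\emph{outer} bimodule, meaning that $\cK$ acts by shrinking the interval from $P$
to~$Q$. Its Hochschild complex is
\[ C_*(\cK;\cM)=\bigoplus_{P_0<\ldots<P_r}\cM(P_0,P_r)\otimes\cK(P_0,P_1)[1]
\otimes\cdots\otimes\cK(P_{r-1},P_r)[1]. \]
Besides the internal differentials, it has one face map for the omission of
each~$P_i$. An \emph{inner} bimodule~$\cN$, on which $\cK$ acts by enlarging the
interval, has the Hochschild cochain complex
\[ C^*(\cK;\cN)=\prod_{P_0<\ldots<P_r}\Hom\bigl(\cK(P_0,P_1)[1]
\otimes\cdots\otimes\cK(P_{r-1},P_r)[1],\,\cN(P_0,P_r)\bigr). \]

\begin{prop}
\label{prop:cut}
{\rm (a)} The inclusion $\bigcup_P\Fib_P\subset\Fib(V,\eta)$ is a weak equivalence.

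{\rm (b)} There is a natural isomorphism $H_*(\cK;\cM)\cong\wt{H}_*(\Fib(V,\eta))$.
On the subcomplex $\cM(P,P)$ it is induced by the inclusion of $\Fib_P$.
\end{prop}

\begin{proof}
(a) Let $\xi_{u,s}$ be a family over a finite complex~$Z$. Suppose that each simplex
of a subcomplex $Z'$ lies in some $\Fib_P$. These simplices involve only finitely
many levels.

Fix $u_0\in Z$, an open interval $J\subset(0,1)$, and $t\in J$. The disc
$D\times\{t\}$ has a collar in standard form, so a small isotopy supported
in $\operatorname{int}D\times J$ makes it convex for $\xi_{u_0,0}$
\cite[Proposition~3.1]{Ho}. The transverse contact vector field can be taken to be
$\partial_t$ near the boundary, since on a standard collar the condition
on such a field involves only derivatives along the ruling.
After pulling back, the germ of $\xi_{u_0,s}$ is a cut~$P$.
For $u$ close to $u_0$, we interpolate linearly between $\xi_{u,s}$ and
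$\xi_{u_0,s}$ with a cut-off function of~$t$. This preserves the contact
condition at $s=0$. Thus, any sufficiently small part of the family can be moved
into a single $\Fib_P$ by a deformation supported in $D\times J$.

Choose disjoint intervals $J_0,\ldots,J_{\dim Z}$ that miss the levels used
on~$Z'$. Cover $Z$ by $\dim Z+1$ finite collections of small open sets, where the
sets within each collection have disjoint closures. Perform the deformation over
the sets of the $i$th collection inside $D\times J_i$, with cut-off functions
on~$Z$. The deformations do not interfere with each other or with the cuts used
on~$Z'$. Afterwards, every simplex of a subdivision of $Z$ lies in some $\Fib_P$.

(b) Distinct cuts at the same level define disjoint subspaces, and
\[ \Fib_{P_0}\cap\ldots\cap\Fib_{P_r}=\Out(P_0,P_r)\times\In(P_0,P_1)\times\cdots
\times\In(P_{r-1},P_r). \]
By the Eilenberg--Zilber theorem, the Mayer--Vietoris complex of the cover in (a)
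is quasi-isomorphic to $C_*(\cK;C_*(\Out))$. So this complex computes the
unreduced homology of $\Fib(V,\eta)$.

It remains to see that $H_*(\cK;\F)=\F$ for the constant bimodule
$\F=C_*(\Out)/\cM$. Remove a ball from $V$ outside the slab, and change
$\eta$ such that the new boundary sphere has disconnected dividing set.
This does not affect $\cK$ or the argument so far. By~(E), the total space and all
the spaces $\Out(P,Q)$ become contractible, which proves the claim.
\end{proof}

\section{The complement of the unknot}
\label{section:unknot}
Let $L_n\subset(S^3,\xist)$ be the Legendrian unknots with ${\tt tb}=-n$ obtained
by stabilising with alternating signs. Choose nested standard neighbourhoods
$N_n$, with complements $V_1\subset V_2\subset\ldots$, whose boundaries are
ruled by the meridians of the~$V_n$. There are nested convex meridional discs
$D_n\subset V_n$ such that $D_{n+1}$ is obtained from $D_n$ by adding
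a collar with one boundary-parallel dividing arc.

We may assume that these discs extend to nested slabs $D_n\times[0,1]$ on
which $\xist$ is $t$-invariant. Indeed, cut the $V_n$ open along the discs and insert
an invariant layer. By Gray stability, the new solid tori are still obtained from
one another by attaching basic slices of the given signs. So by~\cite{Ho}
they embed successively as complements of standard neighbourhoods of the~$L_n$.

For $k\in\Z$ we use the reference plane field $\xist+k$, where the modification
takes place in $V_1$ outside the slab. Cuts and paths for $V_n$ extend by $\xist$
to cuts and paths for $V_{n+1}$. From now on, $\cK$ denotes the union of the
categories of all the~$V_n$. It does not depend on~$k$. We write $\cM^k$ for the
union of the outer bimodules, and similarly for $\In$, $\Out$ and $\Fib_P$.
For $P=Q$, the inner ball is understood to be a thin invariant layer,
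which has weight~$0$ if $\Gamma_P$ has no closed component.

\begin{lem}
\label{lem:dual}
For cuts $P\leq Q$ of $V_n$, the dividing sets on the inner and the outer ball
have the same number of components, and this number does not change with~$n$.
If it is~$1$, then the tight structures on the two balls and on $N_n$ glue to the
tight structure on~$S^3$.
\end{lem}

\begin{proof}
The ruling curves are longitudes of~$N_n$. There is a unique tight structure on a
solid torus with two longitudinal dividing curves. So $N_n$ is an invariant
neighbourhood, with rounded edges, of an annulus bounded by two ruling curves.
Attaching $N_n$ to the inner ball therefore only adds a collar. The boundary of the
enlarged ball is that of the outer ball, and two tight balls glue to the
tight~$S^3$. Passing from $n$ to $n+1$ adds the same boundary-parallel arc to
$\Gamma_P$ and $\Gamma_Q$. After rounding edges, this merely adds a zigzag to
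the dividing set of the inner ball.
\end{proof}

If this number is~$1$, we call the pair $(P,Q)$ \emph{connected}, and we write
$w(P,Q)$ for the weight of the inner ball. The outer ball then has weight
$k-w(P,Q)$. By Lemma~\ref{lem:ball}, passing from $n$ to $n+1$ induces equivalences
on $\In(P,Q)$ and $\Out(P,Q)$. Moreover, if $\Gamma_P$ has no closed component, then
\begin{equation}
\label{eqn:equiv}
\Fib_P\longrightarrow\Fib(S^3,\xist+k)\quad\text{is a weak equivalence.}
\end{equation}
Fix one such cut $P_*$.

For $l\in\Z$, define an inner bimodule $\cT^l$, concentrated in degree~$0$, by
\[ \cT^l(P,Q)=\begin{cases}
\F & \text{if $(P,Q)$ is connected and $w(P,Q)=l$,}\\
0  & \text{otherwise.}
\end{cases} \]
Overtwisted components of $\In$ act by zero. A tight component acts by the
identity of $\F$ if the two tight structures glue to a tight one,
and by zero if not. We call an inner bimodule \emph{standard} if it has
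a finite filtration with quotients of the form $\bigoplus_lW_l\otimes\cT^l$,
where the $W_l$ are arbitrary vector spaces.

The following vanishing result is the core of the paper.

\begin{prop}
\label{prop:rigid}
If $\cN$ is standard, then $H^q(\cK;\cN)=0$ for all $q\geq1$.
\end{prop}

\begin{proof}
Set $\cS^l=H_0(\cM^l)/(1+\tau)$. By~(\ref{eqn:A0}), the space $\cS^l(P,Q)$ is
$\F$ if $(P,Q)$ is connected with $w(P,Q)=l$, and zero otherwise.
We claim that $\cT^l$ is the dual bimodule. Let $P\leq Q'<Q$, and suppose
that the balls belonging to $\In(P,Q')$, $\In(Q',Q)$ and $\Out(P,Q)$ carry tight
structures. By Lemma~\ref{lem:dual}, the first two glue to a tight structure
if and only if the resulting $S^3$ is tight. The same holds for the last two.
So the two actions of $\In(Q',Q)$ are dual to each other, and
likewise on the other side. It follows that
\[ C^*(\cK;W\otimes\cT^l)=\Hom\bigl(C_*(\cK;\cS^l),W\bigr). \]
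For each pair of cuts at most one $l$ contributes, so sums over $l$ are also
products. Hence it suffices to show that $H_q(\cK;\cS^l)=0$ for $q\geq1$.

For an outer bimodule $\cM$, put
$\overline{C}(\cM)=C_*(\cK;\cM)/\cM(P_*,P_*)$. This functor is exact and preserves
quasi-isomorphisms. By Propositions \ref{prop:FT} and~\ref{prop:cut}, the complex
$C_*(\cK;\cM^k)$ computes $\wt{H}_*(\Fib(S^3,\xist+k))$.
By~(\ref{eqn:equiv}), so does its subcomplex $\cM^k(P_*,P_*)$. Therefore
\begin{equation}
\label{eqn:acyclic}
\overline{C}(\cM^k)\ \text{is acyclic for every $k$.}
\end{equation}

Since $\cK$ is concentrated in non-negative degrees, $\cM^k$ is filtered by its
connective covers. The quotients are quasi-isomorphic to $H_d(\cM^k)$, placed
in degree~$d$. The identifications in Lemma~\ref{lem:ball} become canonical
on passing to the image or the cokernel of $1+\tau$. By part (b) of that lemma,
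these two bimodules are
\[ \bigoplus_l(1+\tau)A_{k-l,d}\otimes\cS^l\quad\text{and}\quad
\bigoplus_l\bigl(A_{k-l,d}/(1+\tau)\bigr)\otimes\cS^l. \]

Suppose that not all the complexes $\overline{C}(\cS^l)$ are acyclic. Let $q$ be
the lowest degree in which one of them, say $\overline{C}(\cS^k)$, has homology.
The kernel $\cM'$ of the surjection $\cM^k\rightarrow\cS^k$ is filtered by
sums of the $\cS^l$, placed in non-negative degrees that tend to infinity. So
$\overline{C}(\cM')$ has no homology below degree~$q$. The exact sequence
\[ H_q\overline{C}(\cM^k)\longrightarrow H_q\overline{C}(\cS^k)\longrightarrow
H_{q-1}\overline{C}(\cM') \]
now contradicts~(\ref{eqn:acyclic}). Thus every $\overline{C}(\cS^l)$ is acyclic.
Since $\cS^l(P_*,P_*)$ lies in degree~$0$, the proposition follows.
\end{proof}

We also need a non-linear version of the case $q=1$.

\begin{lem}
\label{lem:section}
Suppose we are given a non-empty set $I_P$ for each cut without closed dividing
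curves, and a bijection $I_P\rightarrow I_Q$ for each tight component of $\In(P,Q)$.
Assume that these bijections are compatible with gluing whenever the result
is tight. Then there are elements $\theta_P\in I_P$ that correspond to each other
under all the bijections.
\end{lem}

\begin{proof}
Take $k=0$. Let $X$ be a tight component of
$\bigcup_P\Fib_P\simeq\Fib(S^3,\xist)$, and set $U_P=X\cap\Fib_P$. This is empty if
$\Gamma_P$ has a closed component. Otherwise $U_P\subset X$ is a weak equivalence
by~(\ref{eqn:equiv}). A point of $U_P\cap U_Q$ determines a tight component
of $\In(P,Q)$. Every tight component arises in this way, by Lemmas \ref{lem:dual}
and~\ref{lem:ball}(c).

The given bijections glue the trivial coverings $U_P\times I_P$ to a covering
of~$X$. It is trivial over $U_{P_*}$, and hence trivial. Any section is constant
over each~$U_P$.
\end{proof}

\section{Obstruction theory}
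\label{section:obstruction}
The next lemma is standard; see~\cite[Chapter~I]{Se} for the terminology.
We include the argument in order to show which groups occur.
Let $\cA$ be a directed dg category concentrated in non-negative
homological degrees, and $\cE$ any dg category.

\begin{lem}
\label{lem:obstruction}
{\rm (a)} Let $f\colon H_0\cA\rightarrow H_0\cE$ be a functor. If
$H^{d+2}(\cA;H_d\cE(f-,f-))=0$ for all $d\geq1$, then $f$ is induced by an
$A_\infty$-functor.

{\rm (b)} Let $G,G'\colon\cA\rightarrow\cE$ be $A_\infty$-functors, and let
$\theta_P\in H_j\cE(GP,G'P)$ be natural with respect to $H_0\cA$. If
$H^{d+1}(\cA;H_{j+d}\cE(G-,G'-))=0$ for all $d\geq1$, then $\theta$ extends to a
closed $A_\infty$-natural transformation. In particular,
$\theta_Q\,G(a)=G'(a)\,\theta_P$ for all $a\in H_*\cA(P,Q)$.
\end{lem}

\begin{proof}
A composable word $a_1|\ldots|a_r$ in the bar complex has degree
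$\sum(|a_i|+1)$. An $A_\infty$-functor is a map $\Phi$ of degree $-1$ from words
to $\cE$ with $\partial\Phi=\Phi d+\Phi\cup\Phi$. Since $f$ is a functor, we can
define $\Phi$ on the words of degree $1$ and~$2$.

Suppose $\Phi$ is defined up to degree $m\geq2$. On words of degree $m+1$,
the expression $\Phi d+\Phi\cup\Phi$ takes values in the $(m-1)$-cycles. It defines
a Hochschild cocycle of degree $m+1$ with coefficients in $H_{m-1}\cE$.
Adding cycles to the values of $\Phi$ in degree $m$ changes this cocycle by
an arbitrary coboundary; there is no quadratic term because $2m>m+1$.
So we can make the cocycle vanish and extend $\Phi$ to degree $m+1$.
Each degree is modified only once, which proves~(a).

Part (b) is the same induction for the linear equation that defines closed
natural transformations. Naturality of $\theta$ gives the extension to words
of degree~$1$. The obstruction on words of degree $d+1$ lies in the stated group.
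\end{proof}

\section{The $3$-sphere}
\label{section:sphere}
\begin{thm}
\label{thm:sphere}
The powers of $x$ are non-zero, and every class in $A_{k,d}$, after multiplication
by a power of~$x$, becomes zero or a power of~$x$. In other words,
$\HH_*(S^3,\xist)=\HH_*(B,\xist)$ is a single copy of $\F$ in degree~$0$.
\end{thm}

\subsection{The contact category of the disc}
The objects of the universal cover of the contact category of $D_N$
are dividing sets~$\Gamma$, together with a homotopy class of plane fields on
$D_N\times[0,1]$ leading from a fixed dividing set to~$\Gamma$. The morphisms
are spanned by the tight structures compatible with these homotopy classes.
The shift functor attaches a bypass triangle. We use the following results
of Honda and Tian, see \cite[Theorem~1.1 and Sections 4--8]{HT}.

\begin{thm}[Honda--Tian]
\label{thm:HT}
There is a finite directed category $\cB_N$, concentrated in degree~$0$, and
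a fully faithful functor $F_N$ from this universal cover to the homotopy category
of the dg category $\cD_N$ of bounded complexes of finitely generated projective
$\cB_N$-modules. It commutes with shifts and sends bypass triangles to
distinguished triangles.

The objects of $\cB_N$ are the images of the \emph{basic} dividing sets. All other
dividing sets without closed components are obtained from these by repeatedly
completing bypass triangles. The basic dividing sets are indexed by the subsets
$I=\{i_1<\ldots<i_a\}$ of $\{1,\ldots,N-1\}$, where $a$ is determined by the Euler
number. The space $\cB_N(I,J)$ is $\F$ if
\[ i_1\leq j_1<i_2\leq j_2<\ldots<i_a\leq j_a, \]
and zero otherwise. The composition of non-zero morphisms
$I\rightarrow J\rightarrow J'$ is non-zero whenever $\cB_N(I,J')\neq0$.
\end{thm}

A cut $P$ of $V_N$ defines an object of the universal cover, with the homotopy
class given by the path from $\xist$ to~$P_0$. By full faithfulness,
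\begin{equation}
\label{eqn:HD}
H_d\cD_N(F_NP,F_NQ)=\cT^d(P,Q)
\end{equation}
for $P\leq Q$, compatibly with composition.

We need one target category for all~$N$. Rather than compare the functors $F_N$,
we fix a non-principal ultrafilter on the natural numbers and take degreewise
ultraproducts of the morphism complexes. This operation is exact, it applies to
sequences of dg categories and $A_\infty$-functors, and the ultrapower of $\F$
is~$\F$. Let $\cD$ be the ultraproduct of the $\cD_N$, and $FP$ the object
$(F_NP)_N$. Then (\ref{eqn:HD}) holds for $\cD$ and all cuts. Sending
overtwisted components to zero, we obtain a functor
$F\colon H_0\cK\rightarrow H_0\cD$. By Proposition~\ref{prop:rigid} and
Lemma~\ref{lem:obstruction}(a), it is induced by an $A_\infty$-functor
\[ \Phi\colon\cK\longrightarrow\cD. \]

The disc $D_3$ has Euler number~$0$, and its three dividing sets without closed
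components form a bypass triangle. Choose cuts $P_0<P_1<\ldots$ that run through
this triangle with $w(P_{i-1},P_i)=0$. By~(\ref{eqn:x}), the class
$x\in H_1\cK(P_{i},P_{i+3})$ is the Massey product of the three bypasses.
An $A_\infty$-functor preserves triple Massey products. The Massey product of
the three maps in a distinguished triangle contains the identity, and here
there is no indeterminacy. Hence $\Phi(x)$ is invertible, and
\begin{equation}
\label{eqn:nonzero}
\Phi(x^k)\ \text{generates}\ H_*\cD(FP_0,FP_{3k})=\F.
\end{equation}
In particular, $x^k\neq0$.

\subsection{Inverting $x$}
For cuts $P<Q$ with isotopic dividing sets and $w(P,Q)=1$, consider the classes
$x,\tau x\in H_1\cK(P,Q)$. If the two dividing sets are isotopic and have a closed
component, we take the zero class instead. Let $\Sigma$ be the set of all these
classes. Form the dg quotient~\cite{Dr} of the category of twisted complexes over
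$\cK$ by the cones of the elements of~$\Sigma$. Let $\cL$ be the category of twisted
complexes over this quotient, and $\lambda\colon\cK\rightarrow\cL$ the natural functor.

\begin{lem}
\label{lem:loc}
{\rm (a)} For $P\leq Q$, the space $H_*\cL(\lambda P,\lambda Q)$ is zero unless
$(P,Q)$ is connected. In the connected case it equals $\HH_*(B,\eta_{w(P,Q)})$, and
$\lambda$ induces the natural map to the direct limit. If $\phi$ is a tight
component of $\In(P,Q)$, then $\lambda(\phi)$ freely generates this space over the
endomorphism ring of either object. The inner bimodules
$H_d\cL(\lambda-,\lambda-)$ are standard.

{\rm (b)} Up to isomorphism, $\lambda P$ depends only on the object of the
universal cover defined by~$P$. Shifts correspond to shifts, and bypass triangles
to distinguished triangles.
\end{lem}

\begin{proof}
(a) Choose cuts $Q=Q_0<Q_1<\ldots$ joined by elements of $\Sigma$, with levels
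tending to~$1$. Let $Y$ be the mapping telescope of the modules $\cK(-,Q_i)$.
By Lemma~\ref{lem:ball}, the homology of $Y(P)$ is as stated. (The class of an
overtwisted path is annihilated by~$x$.)

Precomposition with an element of $\Sigma$ is multiplication by~$x$, up to~$\tau$,
and hence an isomorphism on the homology of~$Y$. The cone of
$\cK(-,Q)\rightarrow Y$ is built from cones of elements of~$\Sigma$.
So $Y$ is the Bousfield localisation of $\cK(-,Q)$, and by~\cite{Ne}
it computes the morphisms into $\lambda Q$. The remaining claims follow from
Lemma~\ref{lem:ball}(b). For the last one, filter by the image of $1+\tau$.

(b) If $P<Q$ define the same object, then composition with a tight component of
$\In(P,Q)$ is bijective on all morphism spaces by~(a). So it is an isomorphism.
The elements of $\Sigma$ identify the shifts.

Given a bypass triangle, choose cuts $P_0<P_1<\ldots$ and a fixed path from the
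stacked bypasses to $\xist$ with these germs, stationary for $s\leq1/2$.
Concatenation with this path defines maps $E_{ij}\rightarrow\In(P_i,P_j)$
that are compatible with gluing. The cycles in~(\ref{eqn:x}) are sent to
elements of~$\Sigma$. The triangle detection lemma, applied to the complexes
$\cL(\lambda P,\lambda P_i)$ for all cuts~$P$, shows that the map from the cone of
$\lambda(b_1)$ to $\lambda P_2$ is an isomorphism.
\end{proof}

\subsection{A functor in the opposite direction}
\begin{lem}
\label{lem:Psi}
For each $N$ there is an $A_\infty$-functor $\Psi_N\colon\cD_N\rightarrow\cL$
such that $\Psi_NF_NP\cong\lambda P$ for all cuts $P$ of~$V_N$.
Under any such isomorphisms, and for every tight component $\phi$ of $\In(P,Q)$,
the morphisms $\Psi_NF_N(\phi)$ and $\lambda(\phi)$ differ by an automorphism
of~$\lambda Q$.
\end{lem}

\begin{proof}
Order the subsets $I$ componentwise. Let $K$ be the simplicial complex of all chains
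$I_0<\ldots<I_r$ with $\cB_N(I_0,I_r)\neq0$. Any two vertices of such a chain are
joined by a non-zero morphism. We build $K$ by adding its vertices in a linear order
that refines the componentwise one. The vertex $J$ is then attached along the order
complex of
\[ \{I\neq J\colon j_{l-1}<i_l\leq j_l\ \text{for all $l$}\},\qquad j_0=0. \]
This set has a least element unless $J$ is the first vertex. So $K$ is contractible.

Choose cuts $P_I$ with $F_NP_I=I$, whose levels increase in the chosen linear order.
By~(\ref{eqn:HD}), the pair $(P_I,P_J)$ is connected exactly when
$\cB_N(I,J)\neq0$, and then it has weight~$0$. Pick a tight component of
$\In(P_I,P_J)$ for each edge of~$K$. These components are multiplicative up
to~$\tau$, and since $H^2(K;\Z_2)=0$ we can choose them to be multiplicative.
This defines a functor $\cB_N\rightarrow H_0\cL$.

By Lemma~\ref{lem:loc}(a), the Hochschild complex of $\cB_N$ with coefficients in
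$H_d\cL$ is the simplicial cochain complex of $K$ with coefficients in a local
system. Its stalk is the degree $d$ part of $R=\HH_*(B,\xist)$. So its cohomology is
this stalk, in degree~$0$ only. By Lemma~\ref{lem:obstruction}(a), our functor lifts
to an $A_\infty$-functor. We extend it to complexes and call the result~$\Psi_N$.

By Lemma~\ref{lem:obstruction}(b), each element $r$ of a homogeneous basis of $R$
extends to a closed natural transformation $T_r$ from $\Psi_N$ to itself.
The map
\begin{equation}
\label{eqn:tensor}
R\otimes H_*\cD_N(X,Y)\longrightarrow H_*\cL(\Psi_NX,\Psi_NY),\quad
r\otimes f\longmapsto T_r\Psi_N(f)=\Psi_N(f)T_r,
\end{equation}
is an isomorphism for objects $X,Y$ of $\cB_N$. By the five lemma it is
an isomorphism for all complexes.

Now suppose that $\Psi_NF_NP\cong\lambda P$ and $\Psi_NF_NQ\cong\lambda Q$, and let
$\phi$ be a tight component of $\In(P,Q)$. Then $F_N(\phi)$ spans
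$H_*\cD_N(F_NP,F_NQ)$. By~(\ref{eqn:tensor}), the morphism $\Psi_NF_N(\phi)$
generates $H_*\cL(\lambda P,\lambda Q)$ over either endomorphism ring.
Write it as $u\lambda(\phi)$. Since $\lambda(\phi)$ is a free generator on both
sides, $u$ has a left and a right inverse. This proves the second claim for such
$P$ and~$Q$.

In particular, the cones of $\Psi_NF_N(\phi)$ and $\lambda(\phi)$ are isomorphic.
By Theorem~\ref{thm:HT} and Lemma~\ref{lem:loc}(b), the first claim
therefore passes from two vertices of a bypass triangle to the third.
It is invariant under shifts, and it holds for basic dividing sets by construction.
For dividing sets with a closed component, both objects are zero.
So it holds for all cuts.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sphere}}
Let $\cL'$ be the ultrapower of $\cL$, and $\Psi\colon\cD\rightarrow\cL'$ the
ultraproduct of the~$\Psi_N$. The diagonal functor $\cL\rightarrow\cL'$ is
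injective on homology. We compare the two $A_\infty$-functors
\[ G=\Psi\circ\Phi\quad\text{and}\quad\lambda \]
from $\cK$ to $\cL'$. Both vanish on overtwisted components.

Let $I_P$ be the set of isomorphisms $GP\rightarrow\lambda P$ in $H_0\cL'$.
By Lemma~\ref{lem:Psi} it is non-empty, and for each tight component $\phi$ of
$\In(P,Q)$ the equation
\[ \theta_Q\,G(\phi)=\lambda(\phi)\,\theta_P \]
defines a bijection $I_P\rightarrow I_Q$. These bijections are compatible with tight
compositions. By Lemma~\ref{lem:section}, we can solve all the equations at once.
So $\theta$ is a natural isomorphism with respect to $H_0\cK$.

This isomorphism identifies the bimodule $H_d\cL'(G-,\lambda-)$ with
$H_d\cL'(\lambda-,\lambda-)$. The latter is the ultrapower of a standard bimodule,
and hence standard. Proposition~\ref{prop:rigid} and
Lemma~\ref{lem:obstruction}(b) now give
\[ \lambda(a)=\theta_Q\,\Psi(\Phi(a))\,\theta_P^{-1}\quad
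\text{for all $a\in H_*\cK(P,Q)$.} \]

Let $a\in A_{k,d}$. After multiplying by a power of $x$ we may assume $k\geq1$,
and we regard $a$ as a class in $H_d\cK(P_0,P_{3k})$.
By~(\ref{eqn:nonzero}), we have $\Phi(a)=c\,\Phi(x^k)$ for some $c\in\F$, with
$c=0$ unless $d=k$. It follows that $\lambda(a)=c\,\lambda(x^k)$.
By Lemma~\ref{lem:loc}(a), this means that $a-cx^k$ vanishes in the direct limit.
Together with $x^k\neq0$, this proves the theorem.\qed

\section{Lens spaces}
\label{section:lens}
We normalise the $d_3$-invariant as in~\cite{GO}, so that $d_3(\xist)=-1/2$ on~$S^3$.

\begin{thm}
\label{thm:lens}
Let $Y$ be the $3$-sphere or a lens space, and $\eta$ any plane field on~$Y$.
Then $\HH_*(Y,\eta)$ is a single copy of $\F$, in degree
\[ \delta(\eta)=d_3(\eta)+\tfrac12-d(Y,\fs_\eta). \]
\end{thm}

We begin with the complement of a rational unknot. Let $V$ be a solid torus whose
boundary has two non-meridional dividing curves. We describe them by the
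primitive class $v\in H_1(\partial V)$ whose intersection number $m(v)$ with the
meridian is positive. Let $e$ be the relative Euler number of $\eta$ on a meridional
disc. It satisfies $e\equiv m(v)-1$ mod~$2$, and it determines $\eta$ up to homotopy
and $\eta\mapsto\eta+k$. We call $(V,\eta)$ \emph{admissible} if $|e|<m(v)$.

If $m(v)\geq2$, then $v=v'+v''$, where the \emph{parents} $v',v''$ are the two
neighbours of $v$ in the Farey graph with $0<m(v'),m(v'')<m(v)$. We order them
such that attaching layers on the outside turns the dividing curves from $v'$
through $v$ to~$v''$. A basic slice~\cite{Ho} of sign $\varepsilon=\pm1$ from
$v'$ to $v$, or from $v$ to $v''$, changes $e$ by $\varepsilon$ times the change in~$m$.

\begin{lem}
\label{lem:torus}
{\rm (a)} If $(V,\eta)$ is not admissible, then $\HH_*(V,\eta)=0$.

{\rm (b)} Consider a basic slice from $v'$ to $v$ with admissible source, or one from
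$v$ to $v''$ with admissible target. Then both source and target are admissible,
and attaching the slice induces an isomorphism on $\HH_*$.

{\rm (c)} Let $V\subset Y$ be the complement of a standard neighbourhood of a
Legendrian rational unknot. Let $\mu$ be the meridian of that neighbourhood, with
$m(\mu)>0$, and suppose that stabilisation changes $v$ to $v+\mu$. If $(V,\eta)$ is
admissible, then $\HH_*(V,\eta)\rightarrow\HH_*(Y,\eta)$ is an isomorphism.
\end{lem}

\begin{proof}
(a) A dividing set on the disc with $m$ arcs and no closed component has
$|\chi(R_+)-\chi(R_-)|<m$. So if $|e|\geq m$, every cut has a closed dividing curve.
Then all the spaces $\Out(P,Q)$ are contractible, and Proposition~\ref{prop:cut}
applies.

(b) The bypass triangle that starts with the slice of sign $\varepsilon$ from $v'$ to
$v$ continues to $v''$ and returns to~$v'$, cf.~\cite{EVZ}. Its second slice has sign
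$-\varepsilon$, because the union of the first two is overtwisted. With
$m'=m(v')$ and $m''=m(v'')$, the three Euler numbers are therefore
$e-\varepsilon m''$, $e$ and $e+\varepsilon m'$. The first and the third term are
admissible, respectively, if and only if
\[ m''-m'<\varepsilon e<m'+m''\quad\text{or}\quad
-m'-m''<\varepsilon e<m''-m'. \]
These conditions exclude each other, and each implies $|e|<m(v)$. The claim now follows
from (a) and Proposition~\ref{prop:triangle}.

(c) By (b), all further stabilisations induce isomorphisms. Now use
Proposition~\ref{prop:FT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
We use induction on $p=|H_1(Y)|$. The case $p=1$ is Theorem~\ref{thm:sphere}.

For $p\geq2$, write $Y=V\cup N$, where the solid torus $N$ has meridian $\mu$ with
$m(\mu)=p$. Let $v$ and $\mu'$ be the parents of~$\mu$, in this order, and put
$q=m(\mu')<p$. Let $Y'=V\cup N'$, where $N'$ has meridian~$\mu'$. This is $S^3$ or a
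lens space, with $|H_1(Y')|=q$. Equip $N$ and $N'$ with their unique tight structures
with dividing class~$v$. Both are standard neighbourhoods of Legendrian rational
unknots, and $Y$ is obtained from $Y'$ by contact $(-1)$-surgery.

Take a plane field on $V$ with dividing class $v$ and Euler number $|e|<p+q$.
Denote its extensions to $Y$ and $Y'$ by $\eta$ and~$\eta'$. There are $p+q$
consecutive possible values of~$e$, so every homotopy class of plane fields on $Y$
arises in this way.

Choose $\varepsilon$ with $\varepsilon e\leq0$. Attach to $V$ a slice from $v$ to $v+\mu$,
and then one from $v+\mu$ to $\mu$, both of sign~$\varepsilon$. Call the resulting
solid tori $V^1\subset V^2$. Then $V^1$ is the complement of a stabilisation of the
core of $N$ in~$Y$. The two slices together form a basic slice from $v$ to
$\mu=v+\mu'$~\cite{Ho}, so $V^2$ is the complement of a stabilisation of the core of
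$N'$ in~$Y'$. The Euler number of $V^2$ is $e+\varepsilon q$, which has absolute value
less than~$p$. So $V^2$ is admissible, and Lemma~\ref{lem:torus} gives isomorphisms
of degree zero
\[ \HH_*(Y,\eta)\cong\HH_*(V^1)\cong\HH_*(V^2)\cong\HH_*(Y',\eta'). \]

It remains to check that $\delta(\eta)=\delta(\eta')$. The second homology of the
surgery cobordism from $Y'$ to $Y$ is generated by a class $S$ with $S^2=-pq$.
This class is formed by the meridional disc of $V$ and $q$ copies of the core of the
handle. The cobordism carries an almost complex structure that induces $\eta'$ and
$\eta$, with $\langle c_1,S\rangle=\pm e$. By the definition of $d_3$, see~\cite{Go},
\[ d_3(\eta)-d_3(\eta')=\frac14\Bigl(1-\frac{e^2}{pq}\Bigr). \]
For $|\langle c_1,S\rangle|<p+q$, the right-hand side also equals
$d(Y,\fs_\eta)-d(Y',\fs_{\eta'})$. This is the recursion formula of Ozsv\'ath and
Szab\'o~\cite[Proposition~4.8]{OS03}, which is proved there by means of the same
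cobordism, with $e$ written as $2i+1-p-q$, $0\leq i<p+q$.
\end{proof}

In particular, in every spin$^c$ structure on a lens space, the $h$-principle fails for
all sufficiently large values of~$d_3$. We can now return from the fibre to the space of
contact structures. Let $Y^\circ$ be the complement of a Darboux ball in~$Y$.

\begin{cor}
\label{cor:cont}
For $Y$ the $3$-sphere or a lens space, connected sum with the loop $x$ gives
\[ \varinjlim_kH_{j+k}\bigl(\Cont(Y^\circ,\eta+k)\bigr)\cong
H_{j-\delta(\eta)}\bigl(\Dist(Y^\circ,\eta)\bigr). \]
In particular, $\varinjlim_kH_{j+k}(\Cont(B,\eta_k))\cong H_j(\Omega^3_0S^2)$.
\end{cor}

\begin{proof}
The gluing map $\Cont(Y^\circ,\eta+k)\times\Fib_1\rightarrow\Cont(Y^\circ,\eta+k+1)$
covers, up to homotopy, the equivalence
$\Dist(Y^\circ,\eta+k)\simeq\Dist(Y^\circ,\eta+k+1)$. So multiplication by $x$ is a map
of Serre spectral sequences. Their direct limit converges, since the filtration by the
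skeleta of the base is exhaustive and bounded below. The class of an overtwisted
point in the fibre is annihilated by~$x$. By Theorem~\ref{thm:lens}, the limiting
$E^2$-page thus consists of the single row $\delta(\eta)$. Its coefficients form a local
system with stalk~$\F$, which is necessarily trivial.
\end{proof}

By Gray stability and Hatcher's theorem~\cite{Ha}, the space $\Cont(B,\eta_k)$,
$k\neq0$, is a classifying space for the group of contactomorphisms of the overtwisted
ball relative to the boundary. So the corollary also computes the stable homology of
these classifying spaces.

We end with the examples from which we started. The overtwisted structures on $L(p,1)$
that contain an exceptional rational unknot with ${\tt tb}_{\mathbb{Q}}=1+1/p$ are given
in~\cite[Section~7]{GO} by a single contact $(+1)$-surgery, with smooth framing $-p$
and rotation number $r\in\{-p,-p+2,\ldots,p\}$. They have $d_3=3/4-r^2/4p$, and their
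spin$^c$ structures have correction term $(1-r^2/p)/4$. Hence $\delta=1$.
In each spin$^c$ structure on $L(p,1)$, these knots therefore lie in precisely that
homotopy class of plane fields whose stable homology is in degree one,
the degree of contact mapping classes.

\end{document}
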